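\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\DD}{\mathbb D}
\newcommand{\bS}{\mathbb S}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\gen}{\mathfrak g}
\newcommand{\ol}{\overline}
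\newcommand{\ul}{\underline}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}\smallskip}

\title[Lang--Vojta up to Frobenius]{Lang--Vojta up to Frobenius for varieties dominating $\G_m^n$ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Lang--Vojta conjecture fails over function fields of characteristic $p$, even for non-isotrivial double covers of $\G_m^2$. We prove a corrected form for all ramified covers of $\G_m^n$ whose monodromy group has order prime to $p$. Every integral point satisfies a multiplicative relation involving boundedly many Frobenius powers of functions whose height is linear in the Euler characteristic. The cover may be split or nonsplit, its branch locus is arbitrary, and the constants depend only on $p$, the dimension and the degree. We also obtain characteristic $p$ versions of the gcd theorem of Corvaja--Zannier and Levin, and of Hilbert irreducibility over tori.
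\end{abstract}

\maketitle

\section{Introduction}

The Lang--Vojta conjecture asserts that integral points on a variety of log general type are not Zariski dense. Over the function field of a curve it also predicts, outside a proper closed subset, a height bound linear in the Euler characteristic of the punctured curve. In characteristic zero, bounds of this kind for ramified covers of $\G_m^2$ are due to Corvaja and Zannier \cite{CZ08,CZ13} in the split case, and to Turchet \cite{Tur} and Capuano and Turchet \cite{CT} in the nonsplit case. Guo, Nguyen, Sun and Wang \cite{GNSW} treated covers of $\G_m^n$ with a position hypothesis on the branch locus, and Gao \cite{Gao} proved the analogous gcd and $abc$ inequalities on abelian varieties. Proofs of Vojta's conjecture in characteristic zero for points of bounded degree have recently been announced \cite{OAI,Peng}; see \cite{LZZ}.

In characteristic $p$ both the conjecture and the main tool of these works break down. Silverman \cite{Sil} showed that the gcd estimate fails. In Example \ref{ex:counter} we give a \emph{non-isotrivial} double cover of $\G_m^2$, of log general type, with dense integral points. For subvarieties of tori the right replacement for degeneracy is known from the work of Moosa and Scanlon \cite{MS} and of Derksen and Masser \cite{DM}. Our purpose is to find and prove such a replacement for ramified covers.

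Let $k$ be an algebraically closed field of characteristic $p$, and let $C$ be a smooth projective curve of genus $\gen$ over $k$, with function field $K$. Let $S\subset C$ be a finite set, and let $\chi$ be a real number with
\[
\chi\ge \max\{1,\ 2\gen-2+\#S\}.
\]
For $m\geq 1$ put
\[
\Theta_m(\chi)=\{c_1^{q_1}\cdots c_m^{q_m}\ :\ c_j\in K^*,\ h(c_j)\le m\chi,\ q_j\in\{1,p,p^2,\dots\}\}.
\]
This set takes the place of the functions of height $O(\chi)$.

Write $X=(X_1,\dots,X_n)$. An absolutely irreducible $F\in K[X,Y]$ of positive degree in $Y$ defines a finite cover of $\G_m^n$, namely the normalization of $\G_{m,\ol K}^n$ in the function field of $F=0$. We call the cover \emph{tame} if $F$ is separable in $Y$ and its Galois group over $\ol K(X)$ has order prime to $p$. This always holds if $p>\deg_YF$. An unramified tame cover is itself a torus, so tame covers of log general type are ramified.

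\begin{thmA}\label{th:A}
Given $p,n,d$, there is an integer $m$ with the following property. Let $F\in K[X,Y]$ have degree at most $d$ and coefficients of height at most $\chi$, and assume that it defines a tame cover. Let $x\in(\cO_S^*)^n$. Suppose that one of the following holds:
\begin{enumerate}
\item the cover is ramified and $F(x,Y)$ has a root in $K$;
\item $F(X_1^N,\dots,X_n^N,Y)$ is irreducible in $\ol K(X)[Y]$ for all $N$ prime to $p$, but $F(x,Y)$ is not irreducible in $K[Y]$.
\end{enumerate}
Then there are $a,b\in\Z^n$ with $|a|,|b|\le m$ and a power $q$ of $p$ such that
\begin{equation}\label{eq:rel}
a+qb\neq0\qquad\text{and}\qquad x^{a+qb}\in\Theta_m(\chi).
\end{equation}
\end{thmA}

The relations \eqref{eq:rel} are very restrictive. Over a global function field whose $S$-unit group has rank $r\ge1$, the torus has about $H^{nr}$ integral points of height at most $H$. Only $O(H^{(n-1)r}(\log H)^{m+1})$ of them lift to a given ramified tame cover (Corollary \ref{cor:count}). Up to the logarithm, this is the size of a proper subtorus.

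The proof depends on the following estimates for common and multiple zeros.

\begin{thmA}\label{th:B}
Given $p,n,d$ and $\varepsilon>0$, there is an integer $m$ with the following property. Let $f,g\in K[X]$ be nonzero and coprime, of degree at most $d$, with coefficients of height at most $\chi$. Let $x\in(\cO_S^*)^n$ satisfy $x^a\notin\Theta_m(\chi)$ for all $a\in\Z^n$ with $0<|a|\le m$. Then $f(x)g(x)\ne0$ and
\[
\sum_{P\notin S}\min\{\ord_P^+f(x),\ord_P^+g(x)\}\le\varepsilon h(x).
\]
If moreover $f$ is absolutely irreducible, is not a monomial, and its nonzero coefficients are $S$-units, then the divisor of $f(x)$ on $C\setminus S$ is $q\Delta$, where $q$ is a power of $p$ and $\sum_P(\Delta(P)-1)^+\le\varepsilon\deg\Delta$.
\end{thmA}

\begin{remark}
The constants do not depend on $k$, $C$ or $S$, and there is no assumption of non-isotriviality, smoothness or general position. There are two limitations. The constants come from a compactness argument and are not explicit. Also, Theorem \ref{th:A} does not treat covers whose monodromy group has order divisible by $p$. Separability is certainly needed, as $Y^p=1+X$ shows.
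\end{remark}

The argument runs as follows. In Section \ref{sec:dep} we show that, in the absence of Frobenius relations, monomials in $x$ are linearly independent over $K^q$ for some $q$ much smaller than $h(x)/\chi$. This controls the orders of their Wronskian. In Section \ref{sec:zeros} we deduce a Subspace Theorem and Theorem \ref{th:B}, using the filtration of Levin \cite{Lev} and the differentiation device of \cite{CZ08}, in the manner of \cite{GSW}. In Section \ref{sec:ram} we conclude that an integral point rarely meets the ramification divisor.

In characteristic zero one would now invoke the bigness of that divisor. This is not enough here, because the components of the branch locus can be met with multiplicities that are powers of $p$ of very different sizes. We restrict the cover instead to an auxiliary curve, along which the components met with the larger powers are constant. We then use the positivity of the log canonical class of pointed curves, established in Section \ref{sec:pos}. Theorem \ref{th:A} is proved in Section \ref{sec:main}, and Section \ref{sec:appl} contains applications and examples.

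\subsection{Connections with Vojta's conjectures and earlier work}
The first part of Theorem \ref{th:B} is a form of Vojta's conjecture for blow-ups of tori. Over number fields it corresponds to Levin's theorem \cite{Lev}. In characteristic $p$, Corvaja and Zannier \cite{CZp} bounded $\gcd(u-1,v-1)$, but their bound contains the term $h(u)h(v)/p$ and so concerns heights small compared with $p$. The second part is the analogue of the bounds for multiple zeros in \cite{CZ08,CT,GNSW}, which are cases of Vojta's general $abc$ conjecture.

Part (2) of Theorem \ref{th:A} is a Hilbert irreducibility theorem over tori; compare \cite{Zan10}. For constant covers, $C=\PP^1$ and $S=\{0,\infty\}$, it is related to the toric Bertini theorem of \cite{FMZ}, of which a version in positive characteristic appears in \cite{Gan}. We do not use the announced results mentioned above.

\section{Setting and Notations}\label{sec:set}

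\subsection{Function fields}
The height $h(u)$ of $u\in K$ is the degree of its polar divisor. We extend it to $\ol K$ by dividing by the degree of a field of definition. For a tuple $x$ we put $h(x)=\sum h(x_i)$ and $x^a=\prod x_i^{a_i}$. We write $\ord^+=\max\{0,\ord\}$ and
\[
\gcd(u,v)=\sum_{P\notin S}\min\{\ord^+_Pu,\ord^+_Pv\}.
\]
The number $1$ counts as a power of $p$.

\subsection{Wronskians}
Let $q$ be a power of $p$, and let $D^{(j)}$ be the Hasse derivatives with respect to a separating element $t$. They are $K^q$-linear for $j<q$. Let $w_1,\dots,w_s\in K$ be linearly independent over $K^q$. By \cite[Theorem 1]{GV} there are integers $0\le\epsilon_1<\dots<\epsilon_s<q$ with $\det(D^{(\epsilon_j)}w_i)\ne0$. Take the lexicographically first such sequence, and put
\[
e=\sum\epsilon_j\le sq,\qquad W(w)=\det(D^{(\epsilon_j)}w_i)\,(dt)^e.
\]
This form is independent of $t$ and satisfies $W(uw)=u^sW(w)$ \cite[Proposition 1.4]{SV}. A change of basis over $K^q$ multiplies it by the determinant. Computing with a local parameter gives
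\begin{equation}\label{eq:W}
\begin{gathered}
\sum_P\ord_PW(w)=e(2\gen-2),\\
\ord_PW(w)\ge s\min_i\ord_Pw_i,\qquad \ord_PW(w)\ge\sum_i\ord_Pw_i-e.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:cramer}
If $w_0=\sum_{i=1}^s\alpha_iw_i$ with $\alpha_i\in K^q$, then $h(\alpha_i)\le s\bigl(2\gen q+\sum_{j=0}^sh(w_j)\bigr)$.
\end{lemma}
\begin{proof}
Assume $\alpha_i\ne0$. Replacing $w_i$ by $w_0$ gives a basis with Wronskian $\alpha_iW(w)$. Both Wronskians have order at least $sm_P$ at $P$, where $m_P=\min_{j\ge0}\ord_Pw_j$. Hence $h(\alpha_i)\le\sum_P(\ord_PW(w)-sm_P)$, and \eqref{eq:W} gives the bound.
\end{proof}

\subsection{Sequences of curves}\label{ss:seq}
From here to the end of Section \ref{sec:main}, $p$ is fixed and $(k,C,S,\chi)$ depends on an index $\nu\in\mathbb N$, which we suppress. We fix a non-principal ultrafilter, and ``almost all $\nu$'' refers to it. For sequences of non-negative reals, $A=O(B)$ means that $A\le cB$ for some constant $c$ and almost all $\nu$. Similarly, $A=o(B)$ means that this holds for every $c>0$. We always have $A=o(B)$ or $B=O(A)$. We assume only that $\chi\ge1$ and $\gen+\#S=O(\chi)$.

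Let $\KK$ and $\ol\KK$ be the ultraproducts of the fields $K$ and $\ol K$; the second is algebraically closed. Powers of $p$, such as $q$, may depend on $\nu$, and $\KK^q$ is the subfield of $q$-th powers. Exponents $a,b\in\Z^n$, degrees of polynomials and lengths of tuples do not depend on $\nu$. A finite collection of varieties and morphisms over $\ol\KK$ specializes to one over $\ol K$ for almost all $\nu$. This preserves degrees, genera, irreducibility and \'etaleness.

Define the field of small functions
\[
L=\{c\in\KK: h(c)=O(\chi)\},
\]
and let $\ol L$ be its algebraic closure in $\ol\KK$. Two modifications of the data are harmless.
\begin{itemize}
\item We may add $O(\chi)$ points to $S$, so that finitely many given elements of $L^*$ become $S$-units.
\item We may adjoin to $K$ an element $\alpha\in\ol L$, and replace $S$ by its preimage. The extension has bounded degree. The new genus is $O(\chi)$, by Castelnuovo's inequality \cite[Theorem 3.11.3]{Sti} for the compositum of $K$ and $k(\alpha)$. The field $\ol L$ does not change.
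\end{itemize}

\section{Multiplicative Dependence between $S$-units}\label{sec:dep}

Let $\Theta\subset\KK^*$ be the group generated by the elements $c^q$, with $c\in L^*$ and $q$ a power of $p$. It is stable under $q$-th powers, and each of its elements has $O(\chi)$ distinct zeros and poles.

\begin{definition}
A tuple $x\in\KK^n$ of $S$-units is
\begin{itemize}
\item \emph{non-sparse} if $x^a\notin\Theta$ for all $a\ne0$;
\item \emph{free} if $x^{a+qb}\notin\Theta$ whenever $a+qb\neq0$ for almost all $\nu$;
\item \emph{balanced} if it is non-sparse and $h(x)=O(h(x^a))$ for all $a\ne0$;
\item \emph{admissible} if it is free or balanced.
\end{itemize}
\end{definition}

Admissible tuples are non-sparse, and a non-sparse tuple satisfies $\chi=o(h(x))$. These properties are preserved by translation by $(L^*)^n$ and by taking preimages under isogenies. They are also preserved by the extensions of Section \ref{ss:seq}, as one sees by taking norms.

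Given a finite family of nonzero elements of $\KK$, call a minimal $L$-linearly dependent subfamily a \emph{circuit}. Call two members \emph{linked} if a chain of circuits joins them. The $L$-spans of the linkage classes form a direct sum. The next lemma is a uniform version of known results on unit equations; compare \cite{HW,DM}.

\begin{lemma}\label{lem:unit}
If two members of a finite family of $S$-units are linked, their ratio lies in $\Theta$.
\end{lemma}
\begin{proof}
It suffices to treat a circuit $u_1,\dots,u_s$, and we argue by induction on $s$. The case $s=2$ is clear. For $s>2$, we enlarge $S$, absorb the coefficients and divide by the last term. So we may assume that $\sum u_i=0$ and $u_s=1$. The $u_i$ are not all constant. Write $u_i=z_i^q$ with $q$ maximal. Then $\sum z_i=0$, and $dz_j\ne0$ for some $j$.

The quotients $\theta_i=(dz_i/z_i)/(dz_j/z_j)$ have height at most $2\gen-2+\#S$, so they lie in $L$. Differentiation gives $\sum_{i<s}\theta_iz_i=0$, with $\theta_j=1$. Hence every circuit among the $z_i$ has fewer than $s$ members. The sum of the $z_i$ over each linkage class vanishes. Since no proper subsum of the $u_i$ vanishes, there is only one class. By induction $z_i\in\Theta$, and so $u_i\in\Theta$.
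\end{proof}

\begin{lemma}\label{lem:indep}
A non-sparse tuple $x$ is algebraically independent over the field generated by $\Theta$. In particular it is algebraically independent over $\ol L$.
\end{lemma}
\begin{proof}
Suppose $\sum\theta_ix^{a_i}=0$, where $\theta_i\in\Theta$ and the exponents may repeat. Enlarge $S$ so that all terms are $S$-units. Each linkage class sums to zero, and $a_i$ is constant on each class by Lemma \ref{lem:unit}. Therefore $\sum_{a_i=a}\theta_i=0$ for every $a$.
\end{proof}

\begin{proposition}\label{prop:q}
Let $x$ be non-sparse and let $\mathbf c$ be a finite tuple in $L$. There is a power $q$ of $p$, with $q\chi=o(h(x))$, such that $x$ is algebraically independent over $\KK^q(\mathbf c)$.
\end{proposition}
\begin{proof}
Fix $j\ge1$, and let $q=q^{(j)}$ be the largest power of $p$ with $q\chi\le h(x)/j$. Then $h(x)=O(q\chi)$. Suppose that $x$ is algebraically dependent over $\KK^q(\mathbf c)$. Then there are monomials $e_i$ in $\mathbf c$, linearly independent over $\KK^q$, such that finitely many products $e_ix^a$ are linearly dependent over $\KK^q$. By Lemma \ref{lem:cramer} there is a nontrivial relation $\sum\alpha_{ia}e_ix^a=0$ with $\alpha_{ia}\in\KK^q$ of height $O(q\chi)$. Each $\alpha_{ia}$ is then the $q$-th power of an element of $L$. This contradicts Lemma \ref{lem:indep}.

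Consequently the following holds for all $\nu$ in a set $I_j$ of the ultrafilter: $q^{(j)}$ is defined, and any polynomial of degree at most $j$ over $K^{q^{(j)}}$ that vanishes at $(\mathbf c,x)$ also vanishes at $(\mathbf c,X)$. Put $j(\nu)=\max\{j\le\nu:\nu\in I_j\}$. This tends to infinity along the ultrafilter, and $q=q^{(j(\nu))}$ has the required properties.
\end{proof}

\section{Counting multiple zeros}\label{sec:zeros}

Throughout this section $x$ is non-sparse. We begin with a Subspace Theorem with small coefficients. The proof combines the Wronskian argument (see \cite{Wan}) with Steinmetz's treatment of moving targets \cite{Ste}.

\begin{proposition}\label{prop:subspace}
Let $g_1,\dots,g_r\in L[X^{\pm1}]$ be linearly independent. Fix finitely many bases of their $L$-span. For each $\nu$ and each $P\in S$, choose one of these bases, say $f_{P,1},\dots,f_{P,r}$. Then
\[
\sum_{P\in S}\sum_{j}\ord_Pf_{P,j}(x)+r\sum_{P\notin S}\min_j\ord_Pg_j(x)\le o(h(x)).
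\]
\end{proposition}
\begin{proof}
Let $\mathbf c$ consist of the coefficients of the $g_j$ and the entries of the transition matrices. Take $q$ as in Proposition \ref{prop:q}. Let $\Lambda_\ell$ be the $\KK^q$-span of the monomials of degree at most $\ell$ in $\mathbf c$. Choose a monomial basis $e_1,\dots,e_s$ of $\Lambda_\ell$, and extend it to a monomial basis $e_1,\dots,e_{s'}$ of $\Lambda_{\ell+1}$. These dimensions grow at most polynomially in $\ell$, so $s'/s$ can be made arbitrarily close to $1$.

The $s'r$ elements $e_ig_j(x)$ form a family $w$ that is linearly independent over $\KK^q$. The $sr$ elements $e_if_{P,j}(x)$ with $i\le s$ are also independent, and lie in the span of $w$. Complete them to a basis $w_P$ with $(s'-s)r$ members of $w$. Then $W(w_P)=\delta_PW(w)$, where $\delta_P$ takes finitely many values in $\KK^*$. Each value is a polynomial in the coordinates of elements of $L$ with respect to the $e_i$. By Lemma \ref{lem:cramer} it has height $O(q\chi)$.

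Now sum \eqref{eq:W} over all points. Use the first lower bound for $w$ when $P\notin S$, and the second for $w_P$ when $P\in S$. The contributions of $e$, of the $\delta_P$ and of the $e_i$ are $O(q\chi)=o(h(x))$. Also $\sum_P\max_j|\ord_Pg_j(x)|\le c\,h(x)$, with $c$ independent of $\ell$. Hence $s$ times the left-hand side of the proposition is at most $2(s'-s)rc\,h(x)+o(h(x))$. Divide by $s$ and let $s'/s$ tend to $1$.
\end{proof}

\begin{proposition}\label{prop:gcd}
If $f,g\in L[X^{\pm1}]$ are nonzero and coprime, then $\gcd(f(x),g(x))=o(h(x))$.
\end{proposition}
\begin{proof}
We may assume that $f,g$ are coprime polynomials. Let $V$ be the space of elements of degree at most $D$ in the ideal $(f,g)$. Its codimension among all polynomials of degree at most $D$ is $r'\le cD^{n-2}$, so its dimension is $r\sim D^n/n!$.

For $P\in S$, list the monomials $X^a$ of degree at most $D$ by decreasing $\ord_Px^a$. Extract greedily a basis $B_P$ of the quotient by $V$. Any other monomial $X^a$ is congruent modulo $V$ to a combination of members $X^b$ of $B_P$ with $\ord_Px^b\ge\ord_Px^a$. The differences $f_{P,a}$ form a basis of $V$, and only finitely many bases arise. Since $\sum_{P\in S}\ord_Px^a=0$ for each $a$,
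\[
\sum_{P\in S}\sum_{X^a\notin B_P}\ord_Pf_{P,a}(x)\ge-\sum_{P\in S}\sum_{X^b\in B_P}\ord_Px^b-O(\chi)\ge-r'Dh(x)-O(\chi).
\]
For a basis $g_j$ of $V$ we have $\sum_{P\notin S}\min_j\ord_Pg_j(x)\ge\gcd(f(x),g(x))-O(\chi)$. Proposition \ref{prop:subspace} therefore gives $\gcd(f(x),g(x))\le(r'D/r)h(x)+o(h(x))$. Now let $D$ grow.
\end{proof}

Let $f\in L[X^{\pm1}]$ be absolutely irreducible, with $S$-unit coefficients. After dividing by one of its terms, we write
\[
f=\sum_{i=0}^rc_iX^{a_i},\qquad c_0=1,\quad a_0=0,\quad r\ge1.
\]
We call $y_i=c_ix^{a_i}$ the \emph{terms} of $f(x)$. Let $M_f$ be the lattice generated by the $a_i$, and put
\[
H_f=\sum_ih(y_i),\qquad \lambda_P(f)=\ord_Pf(x)-\min_i\ord_Py_i\ge0 .
\]
The values of $x$ on a basis of $M_f$ form a non-sparse tuple of height comparable to $H_f$. We may apply the preceding propositions to that tuple. Let $q_f$ be the largest power of $p$ such that all the terms are $q_f$-th powers, say $y_i=z_i^{q_f}$. Put $N_f=H_f/q_f$. Let $\Delta_f$ be the divisor of $\sum z_i$ on $C\setminus S$, so that $\lambda_P(f)=q_f\Delta_f(P)$ for $P\notin S$.

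\begin{proposition}\label{prop:mult}
With this notation:
\begin{enumerate}
\item $\sum_{P\in S}\lambda_P(f)=o(H_f)$, and $\deg\Delta_f$ is comparable to $N_f$;
\item $\sum_P(\Delta_f(P)-1)^+=o(N_f)$;
\item the number of points of $\Delta_f$ at which all the functions $(X_j\partial f/\partial X_j)(x)$ vanish is $o(N_f)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Proposition \ref{prop:subspace} to the monomials $c_iX^{a_i}$. At $P\in S$, use the basis in which $f$ replaces a monomial whose value has least order. This gives the first assertion of (1). The second follows, since $\sum_P\lambda_P(f)$ is the projective height of $(y_0:\dots:y_r)$.

Express a basis of $M_f$ as integer combinations of the $a_i$, and form the corresponding monomials in the $z_i$. We obtain a tuple $w$ of $S$-units and a homomorphism $\gamma:M_f\to L^*$ such that
\begin{equation}\label{eq:w}
(w^a)^{q_f}=\gamma(a)\,x^a\qquad(a\in M_f).
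\end{equation}
So $w$ is non-sparse. The quotient $\tilde c_i=z_i/w^{a_i}$ lies in $L$, because its $q_f$-th power does. Thus $h(w)$ is comparable to $N_f$, and
\[
\sum z_i=\tilde f(w),\qquad\text{where }\tilde f=\sum\tilde c_iX^{a_i}\in L[M_f].
\]
Raising the coefficients of $\tilde f$ to the power $q_f$ gives a translate of $f$. Hence $\tilde f$ is irreducible. Comparing Newton polytopes shows that $\tilde f$ is coprime to every nonzero polynomial $\sum\theta_i\tilde c_iX^{a_i}$ with $\theta_0=0$ and $\theta_i\in L$.

By the maximality of $q_f$, some form $\omega=dz_j/z_j$ is nonzero. It is regular outside $S$ and has $O(\chi)$ zeros. Taking $\theta_i=(dz_i/z_i)/\omega$ gives a polynomial $f^*$, coprime to $\tilde f$, with $d(\tilde f(w))=f^*(w)\,\omega$. Therefore
\[
\sum_P(\Delta_f(P)-1)^+\le\gcd(\tilde f(w),f^*(w))+O(\chi).
\]
Assertion (2) follows from Proposition \ref{prop:gcd} applied to $w$.

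Finally, $f$ is not a $p$-th power over $\ol L$. So for some $j$ the $j$-th coordinates of the $a_i$ are not all divisible by $p$. Take these coordinates as the $\theta_i$. The resulting polynomial is coprime to $\tilde f$, and its value at $w$ is the $q_f$-th root of $(X_j\partial f/\partial X_j)(x)$. Proposition \ref{prop:gcd} gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B}]
If no $m$ works, choose a counterexample for $m=\nu$. The resulting tuple $x$ is non-sparse, and $f,g$ define coprime polynomials over $L$. This contradicts Lemma \ref{lem:indep} and Propositions \ref{prop:gcd} and \ref{prop:mult}.
\end{proof}

Two different polynomials can have very different values of $q_f$. The next result compares their zeros. It is the only place where relations with $b\ne0$ are needed.

\begin{proposition}\label{prop:disjoint}
Let $x$ be admissible, and let $f,g$ be as above and not associate. Then $\Delta_f$ and $\Delta_g$ have $o(N_f+N_g)$ points in common.
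\end{proposition}
\begin{proof}
Assume $q_f\le q_g$, and put $q=q_g/q_f$. Suppose first that $q=O(1)$. Proposition \ref{prop:gcd}, applied on the lattice $M_f+M_g$, bounds the number of common points by $o(H_f+H_g)/q_f$, as required.

Now let $q$ tend to infinity. If $x$ is balanced, then $H_f$ and $H_g$ are comparable. So $N_g=o(N_f)$, and the claim is trivial.

If $x$ is free, let $w_f,w_g$ be the tuples of \eqref{eq:w}. Suppose that $w_f^aw_g^b\in\Theta$, with $a\in M_f$ and $b\in M_g$. Raising to the power $q_g$ gives $x^{qa+b}\in\Theta$. Hence $qa+b=0$ for almost all $\nu$, and $a=b=0$. Thus the joint tuple $(w_f,w_g)$ is non-sparse. Apply Proposition \ref{prop:gcd} to $\tilde f$ and $\tilde g$, written in disjoint sets of variables.
\end{proof}

\section{The Ramification Divisor}\label{sec:ram}

Let $x$ be admissible. By Lemma \ref{lem:indep} we may identify $\ol L(x)$ with $\ol L(X)$. Let $y\in\KK$ generate a finite separable extension of this field, whose Galois closure has group $G$ of order prime to $p$. Assume that the corresponding cover of $\G_m^n$ is ramified. Let $\cB$ be a set of equations for the components of its branch divisor. After extending $K$ and $S$, they are normalized as in Section \ref{sec:zeros}.

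Extending $K$ further, we find a regular finitely generated $\Fp$-subalgebra $A\subset L$, with fraction field $E$, such that:
\begin{itemize}
\item $A$ is generated by units, and the coefficients of all $g\in\cB$ are units of $A$;
\item the Galois closure is defined over $E$, with group $G$, and is finite \'etale over the complement of the divisors $g=0$ in $\G^n_{m,A}$.
\end{itemize}
Let $\pi:\cX\to\G^n_{m,A}$ be the normalization in $E(x,y)$. Enlarge $S$ so that the generators of $A$ are $S$-units. For almost all $\nu$, the point $x$ gives a morphism $\sigma:C\setminus S\to\G^n_{m,A}$. Since $\pi$ is finite, $y$ gives a lift $\tilde\sigma:C\setminus S\to\cX$.

We call $P\in C$ \emph{clean} if $P\notin S$ and $\pi$ is \'etale at $\tilde\sigma(P)$.

\begin{proposition}\label{prop:ram}
Let $N=\max_{g\in\cB}N_g$. For each $g\in\cB$,
\[
\sum_{P\text{ not clean}}\lambda_P(g)=o(q_gN).
\]
\end{proposition}
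\begin{proof}
The points of $S$ contribute $o(H_g)$, by Proposition \ref{prop:mult}(1). Let $P$ be a simple point of $\Delta_g$ that lies on no other $\Delta_{g'}$, and at which some $(X_j\partial g/\partial X_j)(x)$ does not vanish. By Propositions \ref{prop:mult} and \ref{prop:disjoint}, the rest of $\Delta_g$ has degree $o(N)$. So it suffices to show that such a point $P$ is clean.

Near $\sigma(P)$ the cover is \'etale outside the regular divisor $g=0$. By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, the strict henselization of $\cX$ at $\tilde\sigma(P)$ is obtained by adjoining an $e$-th root of $g$, where $e$ divides $\#G$. Pulling back by $\tilde\sigma$ shows that $e$ divides $\ord_Pg(x)=q_g$. Hence $e=1$.
\end{proof}

\section{Positivity of the log canonical class}\label{sec:pos}

In this section $\nu$ is fixed. We show that a pointed curve has small moduli if it has a point with large neighbourhoods at all places. The Hodge index computation is classical; compare \cite{Szp}.

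For a family of stable pointed curves $(\mathcal Y,\mathcal D)$, let $\kappa_1$ be the push-forward of $c_1(\omega(\mathcal D))^2$. This class is ample on the coarse moduli space $\ol M_{\gamma,r}$ over $\Fp$ \cite{Cor}. This also follows from the unpointed case \cite[Corollary 5.18]{Mum}, by attaching a fixed pointed curve of genus $2$ at each marking. We fix a projective embedding given by a multiple of $\kappa_1$.

\begin{proposition}\label{prop:pos}
Let $(Y,D)$ be a smooth $r$-pointed curve of genus $\gamma$ over $\ol K$, with $\varkappa=2\gamma-2+r>0$. Let $\eta\in Y(\ol K)\setminus D$, and let $s$ be a local parameter at $\eta$. Let $\mu_P\ge0$, for $P\in C$, be real numbers, all but finitely many of them zero.

Assume the following for every $P$ and every absolute value on $\ol K$ extending $\exp(-\ord_P)$. Over the completion of $\ol K$, the map $s$ has an analytic section on the open disc $|s|<\exp(-\mu_P)$, with values in $Y\setminus D$, sending $0$ to $\eta$.

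Then the moduli point of $(Y,D)$ has height at most $c\sum_P\mu_P$, where $c$ depends only on $\gamma$, $r$ and the embedding.
\end{proposition}
\begin{proof}
After a finite base change, we may assume that all the data are defined over $K$ and that $(Y,D)$ has a stable model over $C$. Both sides of the inequality scale by the degree. Let $\mathcal Y$ be the minimal desingularization of this model. Put $\cL=\omega_{\mathcal Y/C}(\mathcal D)$, and let $\bar\eta$ be the section defined by $\eta$.

The class $\cL-\varkappa\bar\eta$ has degree zero on the fibres. By the Hodge index theorem its square is at most $0$. By adjunction, $-\bar\eta^2=\omega\cdot\bar\eta\le\cL\cdot\bar\eta$. Thus
\[
\deg\kappa_1=\cL^2\le(2\varkappa+\varkappa^2)\,\cL\cdot\bar\eta .
\]
It remains to show that $ds$, viewed as a rational section of $\bar\eta^*\cL$, has order at most $\mu_P$ at $P$.

The complement in $(Y\setminus D)^{\rm an}$ of the skeleton of the stable model is a disjoint union of open discs. Every open disc in $Y\setminus D$ lies in one of them \cite[\S\S3--4]{BPR}. Let $\xi$ be a coordinate of radius $1$ on the component containing $\eta$. Then $d\xi$ generates $\bar\eta^*\cL$ at $P$. Indeed, let $\zeta$ be a coordinate on the stable model at the reduction of $\eta$. At a smooth unmarked point the generator is $d\zeta$, and the component is $|\zeta-\zeta(\eta)|<1$. At a node or a marking the generator is $d\zeta/\zeta$, and the component is $|\zeta-\zeta(\eta)|<|\zeta(\eta)|$.

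The function $\xi$ is bounded by $1$ on the given disc. Hence $|d\xi/ds|\le\exp(\mu_P)$ at $\eta$, which is the required bound.
\end{proof}

\section{Geometric Lang--Vojta for ramified covers of $\G_m^n$}\label{sec:main}

Theorem \ref{th:A} is a consequence of the following statement.

\begin{theorem}\label{th:closure}
Let $x$ be admissible and let $y\in\KK$. If $y$ lies in a Galois extension of $\ol L(x)$ of degree prime to $p$, then $y\in\ol L(x_1^{1/N},\dots,x_n^{1/N})$ for some $N$ prime to $p$.
\end{theorem}

\begin{proof}
We argue by induction on the degree of $y$ over $\ol L(x)$, the case of degree $1$ being trivial.

\step{1}{It suffices to exclude a primitive ramified cover.}

Choose a minimal intermediate field $\ol L(x,y')\neq\ol L(x)$ of $\ol L(x,y)$. After extending $K$, we have $y'\in\KK$. Suppose that this field is unramified over $\G_m^n$. \'Etale covers of a torus with monodromy prime to $p$ are Kummer covers. So the field equals $\ol L(x')$, where $x'$ is a preimage of $x$ under an isogeny of degree prime to $p$. After extending $K$ again, $x'$ is an admissible tuple of $S$-units, and the induction hypothesis applies to $x'$ and $y$.

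Otherwise we replace $y$ by $y'$. We are then in the situation of Section \ref{sec:ram}, and $G$ acts faithfully and primitively on the conjugates of $y$. We derive a contradiction.

Choose $f\in\cB$ with $N_f$ maximal. Call $g\in\cB$ \emph{deep} if $q_f=o(q_g)$. Let $\DD$ be the union of the fields $\KK^Q$, over all powers $Q$ of $p$ with $q_f=o(Q)$. Then $g$ is deep exactly when all the terms of $g(x)$ lie in $\DD$.

The field $\DD$ is algebraically closed in $\KK$. Indeed, an element algebraic over $\KK^Q$ is purely inseparable of bounded degree over $K^Q$, so it lies in $\KK^{Q/p^j}$ for a fixed $j$. For the same reason, the extensions of Section \ref{ss:seq} change neither the set of deep polynomials nor the orders of magnitude of the $q_g$ and $N_g$.

\step{2}{After a translation, all coefficients of the deep polynomials lie in $\DD$, and some coefficient $c$ of $f$ does not.}

A change of coordinates $X\mapsto\rho X$, with $\rho\in(L^*)^n$, does not alter the terms of any $g(x)$. Let $M'$ be the sum of the lattices $M_g$ with $g$ deep. For each $b$ in a basis of $M'$ there is $c_b\in L^*$ with $c_bx^b\in\DD$. After extending $K$, choose $\rho$ with $\rho^b=c_b$ for all these $b$, and translate by it. Now $x^a\in\DD$ for all $a$ in the saturation of $M'$. So the coefficients of the deep polynomials lie in $\DD$.

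Some term $c_ix^{a_i}$ of $f(x)$ is not in $\DD$. If $c_i\notin\DD$ we are done. Otherwise $a_i$ is not in the saturation of $M'$. Choose a cocharacter $\phi$ orthogonal to $M'$ but not to $a_i$. By Riemann--Roch there is $\zeta\in L$ that is not a $p$-th power, and then no nonzero power of $\zeta$ lies in $\DD$. Translation by $\phi(\zeta)$ fixes the coefficients of the deep polynomials and moves $c_i$ out of $\DD$.

In these coordinates we choose $A$, $E$ and $\cX$ as in Section \ref{sec:ram}.

\step{3}{Construction of an auxiliary cover of curves $Y\to B$.}

The element $c$ is transcendental over $E\cap\DD$. Take a transcendence basis of $E$ over $\Fp$ that contains $c$ and a transcendence basis of $E\cap\DD$. Remove $c$, and let $\Omega\subset\ol L$ be the algebraic closure of the field generated by the remaining elements. Then $\Omega$ contains the coefficients of the deep polynomials, it does not contain $c$, and $\Omega E$ is a function field in one variable over $\Omega$.

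Choose a smooth affine model $B=\Spec R$ of $\Omega E$ with $A\subset R$. After shrinking, we may assume that
\[
R=\Omega[\tau,z,1/\delta]/(\Phi),
\]
where $\Phi,\delta\in\Omega[\tau,z]$, and $\partial\Phi/\partial z$, $\tau$ and $1-\tau$ are units of $R$. We regard $B$ as a curve over $\ol\KK$. For $u\in R$ we write $\ul u$ for the corresponding function on $B$. The inclusion $R\subset\ol L$ is a point $t\in B(\ol L)$, with $\ul u(t)=u$.

Map $B$ to $\G^n_{m,A}$ by using the inclusion $A\subset R$ and the constant value $X=x$. The equation $g=\sum c_iX^{a_i}$ pulls back to the function
\[
\ul g=\sum\ul{c_i}\,x^{a_i},\qquad\text{with }\ \ul g(t)=g(x)\neq0.
\]
If $g$ is deep, then $\ul g$ is a nonzero constant. Let $Y^\circ\to B$ be the normalized pull-back of $\cX$. Let $Y$ be its smooth completion and $D=Y\setminus Y^\circ$. The element $y$ gives a point $\eta\in Y^\circ$ above $t$.

We claim that $\ul f$ has a zero on $B$, that $Y^\circ\to B$ is branched at every such zero, and that $Y$ is connected.

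The polynomial $f$ has constant term $1$ and a coefficient outside $\Omega$, so it divides no nonzero element of $\Omega[X^{\pm1}]$. Being prime, it generates a maximal ideal of $R\otimes_\Omega\Omega(X)$. The cover is ramified at this ideal, with indices prime to $p$. Our curve is obtained from this ring by the extension of constants $\Omega(X)\to\ol\KK$, $X\mapsto x$, which is injective by Lemma \ref{lem:indep}. In an extension of constants, a closed point splits into points whose multiplicities are powers of $p$. So the ramification persists at every zero of $\ul f$.

The monodromy group of $Y^\circ\to B$ is therefore nontrivial. It is the geometric monodromy group of a cover with arithmetic monodromy group $G$, so it is normal in $G$. A nontrivial normal subgroup of a primitive group is transitive. This proves the claim. Finally, $\#D\ge3$, because $\ul\tau$ and $1-\ul\tau$ are nonconstant units on $Y^\circ$.

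\step{4}{The moduli point of $(Y,D)$ has height $o(H_f)$.}

Extend $K$ so that $\tau$, $z$ and the coefficients of $\Phi$ and $\delta$ lie in $L$. Put $s=\ul\tau-\tau$, a local parameter at $t$ and at $\eta$. We work with almost all $\nu$, and with an absolute value above a point $P\in C$.

By Hensel's lemma, $s$ has an analytic section through $t$, with values in $B$, on a disc $|s|<\exp(-e_P)$. We can take for $e_P$ a fixed multiple of $\sum_\alpha|\ord_P\alpha|$. Here $\alpha$ runs over the nonzero elements among the coefficients of $\Phi$ and $\delta$ and the values of $\tau,z,\delta,\partial\Phi/\partial z$ at $t$. Hence $\sum_Pe_P=O(\chi)$. An analytic function without zeros on an open disc has dominant constant term. So on this disc
\begin{equation}\label{eq:unit}
|\ul u/u-1|<1\qquad\text{for every unit $u$ among our generators and coefficients.}
\end{equation}

Suppose that $P$ is clean. By \eqref{eq:unit}, the whole disc maps to the residue class of $\sigma(P)$. Since $\pi$ is \'etale at $\tilde\sigma(P)$, the disc lifts to $Y^\circ$ through $\eta$. We put $\mu_P=e_P$.

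Suppose that $P$ is not clean. We put
\[
\mu_P=e_P+\sum_{g\text{ not deep}}\lambda_P(g).
\]
By \eqref{eq:unit}, on the disc of radius $\exp(-e_P)$ the function $\ul g$ is bounded by the largest absolute value of a term of $g(x)$. Its value at the centre is $\exp(-\lambda_P(g))$ times that bound. By the Schwarz lemma it has no zero for $|s|<\exp(-e_P-\lambda_P(g))$. The deep $\ul g$ have no zeros at all. So the cover is finite \'etale over the disc $|s|<\exp(-\mu_P)$. Its monodromy group has order prime to $p$, so it splits there \cite[Theorem 6.3.2]{Ber}. Again the disc lifts through $\eta$.

If $g$ is not deep, then $q_gN_f=O(H_f)$. Proposition \ref{prop:ram} now gives $\sum_P\mu_P=o(H_f)$, and Proposition \ref{prop:pos} completes this step.

\step{5}{Conclusion.}

The elements of $\ol\KK$ of height $o(H_f)$ form an algebraically closed field $\bS$ containing $\ol L$. By Step 4, the pointed curve $(Y,D)$ is the base change of a pointed curve $(Y_0,D_0)$ over $\bS$.

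Every unit on $Y^\circ$ is a scalar multiple of a unit defined over $\bS$. Write $\ul\tau=\alpha u$ and $1-\ul\tau=\beta v$, with $u,v\in\bS(Y_0)$ and $\alpha,\beta\in\ol\KK$. Since $u,v$ are linearly independent, the equation $\alpha u+\beta v=1$ forces $\alpha\in\bS$. Thus $\ul\tau\in\bS(Y_0)$. Every element of $R$ is algebraic over $\Omega(\tau)$, and $\bS(Y_0)$ is algebraically closed in $\ol\KK(Y)$. Hence the map $Y^\circ\to B$ is defined over $\bS$, and so are its branch points.

By Step 3, all zeros of $\ul f$ on $B$ are therefore defined over $\bS$. The points at infinity of $B$ are defined over $\Omega$. It follows that $\ul f$ is a scalar multiple of a function defined over $\bS$.

Since $\ul c$ is nonconstant, we can choose $b\in B(\Omega)$ with $\ul c(b)\ne c$. Put $f_b=\sum\ul{c_i}(b)X^{a_i}$, where $f=\sum c_iX^{a_i}$, and extend $K$ so that its coefficients lie in $L$. The points $t$ and $b$ are defined over $\bS$, so
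\[
f(x)/f_b(x)=\ul f(t)/\ul f(b)\in\bS .
\]
On the other hand, $f_b\ne f$, and the two polynomials have the same support and the same constant term. So they are coprime. By Propositions \ref{prop:gcd} and \ref{prop:mult}(1), applied on $M_f$,
\[
h\bigl(f(x)/f_b(x)\bigr)\ge q_f\deg\Delta_f-\gcd(f(x),f_b(x))\ge c'H_f
\]
for some constant $c'>0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
If no $m$ works, choose a counterexample for $m=\nu$. The same one of the two cases occurs for almost all $\nu$. The tuple $x$ is free, and the polynomials $F$ define an absolutely irreducible polynomial over $L$. Its splitting field over $\ol L(X)$ specializes for almost all $\nu$, so it is separable of degree prime to $p$.

In case (1) there is a root $y\in\KK$ of $F(x,Y)$. By Theorem \ref{th:closure}, $F$ has a root in $\ol L(X^{1/N})$ for some $N$ prime to $p$. Specializing, we find that the cover is unramified for almost all $\nu$, a contradiction.

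In case (2) the polynomial $F(x,Y)$ has degree $\deg_YF$, by Lemma \ref{lem:indep}. It has a nontrivial proper monic factor over $\KK$. The coefficients of this factor lie in the splitting field, so Theorem \ref{th:closure} applies to each of them. Hence $F$ is reducible over $\ol L(X^{1/N})$ for some $N$ prime to $p$. Specializing again gives a contradiction.
\end{proof}

\section{Applications}\label{sec:appl}

Let $\pi:V\to\G_m^n$ be a finite surjective morphism, with $V$ geometrically integral. Choose a regular function on $V$ that generates its function field over that of the torus. Its minimal polynomial, after clearing monomial denominators, is a polynomial $F$ such that $F(x,Y)$ has a root in $K$ whenever $x\in\pi(V(K))$. We say that $\pi$ is tame, or ramified, if the cover defined by $F$ is.

\begin{cor}\label{cor:count}
Let $K_0$ be a global function field of characteristic $p$, and let $U$ be a group of $S$-units of $K_0$, of rank $r\ge1$. Let $\pi$ be tame, ramified and defined over $K_0$. There is $m$ such that, for $H\ge2$,
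\[
\#\{x\in U^n\cap\pi(V(K_0)):h(x)\le H\}=O\bigl(H^{(n-1)r}(\log H)^{m+1}\bigr).
\]
\end{cor}
\begin{proof}
Apply Theorem \ref{th:A} over $K=\Fp K_0$, with $\chi$ fixed. Taking orders in \eqref{eq:rel} gives
\[
\ord_Px^a+q\ord_Px^b-\sum_{j=1}^mq_j\ord_Pc_j=0\qquad(P\in S).
\]
All the orders are $O(H)$, and those of the $c_j$ are bounded. Arrange $1,q,q_1,\dots,q_m$ in increasing order. Cut the list into blocks wherever two consecutive terms have ratio greater than $cH$, for a large constant $c$. The contribution of the first block is divisible by the next power and is smaller than it, so it vanishes. The same then holds for each block in turn.

Since $a+qb\ne0$, some block involves a nontrivial character of $x$. Divide its equation by its least power. The remaining powers are at most $(cH)^{m+1}$. So $x$ satisfies one of $O((\log H)^{m+1})$ systems, each prescribing the divisor of $x^e$ for some $e\neq0$. In such a system one coordinate of $x$ is determined by the others up to a root of unity in $K_0$. So it has $O(H^{(n-1)r})$ solutions.
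\end{proof}

For cyclic groups the conclusion is sharper. It resembles Derksen's form of the Skolem--Mahler--Lech theorem \cite{Der}.

\begin{cor}\label{cor:cyclic}
Let $\pi$ be tame and ramified. Let $\gamma\in(K^*)^n$ have coordinates that are multiplicatively independent modulo $k^*$. There are integers $N,m\ge1$ such that, whenever $\gamma^\ell\in\pi(V(K))$, the integer $N\ell$ is a sum of at most $m$ terms $\pm p^j$.
\end{cor}
\begin{proof}
Otherwise choose a counterexample $\ell_\nu$ for $N=\nu!$ and $m=\nu\cdot\nu!$. Keep $C$, $S$ and $\chi$ fixed, with $\gamma$ a tuple of $S$-units, and put $x=\gamma^{\ell_\nu}$.

Suppose $x^a\in\Theta$ with $a\ne0$. Take the order at a zero of $\gamma^a$. It shows that a fixed positive multiple of $\ell_\nu$ is a sum of boundedly many terms $\pm p^j$, contrary to the choice of $\ell_\nu$. So $x$ is non-sparse, and it is clearly balanced. Theorem \ref{th:closure} then shows that $\pi$ is unramified, a contradiction.
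\end{proof}

For instance, let $e\ne p$ be prime. Let $f\in K[X]$ be a polynomial that is not a monomial times an $e$-th power over $\ol K$. Then the linear recurrence $f(\gamma^\ell)$ can be an $e$-th power in $K$ only for indices $\ell$ as in Corollary \ref{cor:cyclic}. This is a strong characteristic $p$ form of Pisot's root conjecture; see \cite{Zan00,GSW} for characteristic zero.

Next we consider complements of divisors in projective space, the application that motivated \cite{CZ13,CT}.

\begin{cor}
Let $g_0,\dots,g_n$ be forms over $K$, of degrees $d_0,\dots,d_n$, defining a simple normal crossings divisor $D\subset\PP^n$ of degree at least $n+2$. Let $e$ be the least common multiple of the $d_i$, and assume $p>e^n$. There is an integer $m$, independent of $S$, with the following property. If the functions $x_i=g_i^{e/d_i}/g_0^{e/d_0}$ take $S$-unit values at a point of $\PP^n(K)\setminus D$, then these values satisfy a relation \eqref{eq:rel} with $\chi=\max\{1,2\gen-2+\#S\}$.
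\end{cor}
\begin{proof}
The $x_i$ define a finite map $\PP^n\setminus D\to\G_m^n$ of degree $e^n<p$, which is therefore tame. It is ramified, because $\PP^n\setminus D$ is of log general type. Apply Theorem \ref{th:A}, with $\chi$ multiplied by a constant depending on the forms.
\end{proof}

We end with examples showing that Frobenius relations cannot be replaced by a Zariski closed exceptional set. In both, $K=k(t)$ and $S=\{0,1,\infty\}$.

\begin{example}
For $x=(t^{q-1},(1-t)^{q-1})$ we have $\gcd(x_1-1,x_2-1)=q-2$ and $h(x)=2(q-1)$, as in \cite{Sil}. So the Frobenius powers in Theorem \ref{th:B} are needed. For odd $p$, the surface $Y^2=(1+X_1)(1+X_2)$ has a point above $(u,u^q)$ for every $S$-unit $u$ and every $q$. These points illustrate the term $qb$ in \eqref{eq:rel}.
\end{example}

\begin{example}\label{ex:counter}
Let $p$ be odd, and fix distinct $\lambda,\mu\in\mathbb F_{p^2}\setminus\{0,1\}$. For $s\in K$ put $\ell_s=sX_1+(1-s)X_2-1$. Consider the double cover $V$ of $\G_m^2$ given by
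\[
Y^2=-t(1-t)(\lambda-t)(\mu-t)\,\ell_\lambda\ell_\mu\ell_t .
\]
It is branched along three lines through $(1,1)$, which are transverse to the boundary of $\G_m^2$ in $\PP^2$ and avoid its singular points. The only singularity of $V$ is a rational double point of type $D_4$. The log canonical class is the pull-back of $\frac32$ times a line, so $V$ is of log general type.

The surface $V$ is not isotrivial. If it were, the units $X_1,X_2$ would be scalar multiples of functions on a constant model. A translate of the branch locus would then be defined over $k$. The triple point forces the translation to be constant, whereas the line $\ell_t=0$ is not.

Nevertheless $V$ has dense integral points. At $x=\bigl(u/v,(1-u)/(1-v)\bigr)$ we have
\[
\ell_s(x)=\frac{(u-v)(s-v)}{v(1-v)} .
\]
Take $u=t^{q^2}$ and $v=t^q$, with $q>1$ a power of $p^2$. Then $x$ is a pair of $S$-units, and the right-hand side of the equation of $V$ equals
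\[
(t^q-t)^{3q+1}\,\bigl((\lambda-t)(\mu-t)\bigr)^{q+1}\,\bigl(t(1-t)\bigr)^{1-3q},
\]
which is a square. A nonzero polynomial in $k[t,u,v]$ does not vanish at $(t,t^{q^2},t^q)$ when $q$ is large, and the map $(u,v)\mapsto x$ is dominant. Hence these points are Zariski dense in $V$.
\end{example}

\begin{thebibliography}{GNSW}

\bibitem[BPR]{BPR} M. Baker, S. Payne and J. Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, Contemp. Math. 605 (2013), 93--121.

\bibitem[Ber]{Ber} V. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993), 5--161.

\bibitem[CT]{CT} L. Capuano and A. Turchet, \emph{Lang--Vojta conjecture over function fields for surfaces dominating $\G_m^2$}, arXiv:1911.07562.

\bibitem[Cor]{Cor} M. Cornalba, \emph{On the projectivity of the moduli spaces of curves}, J. Reine Angew. Math. 443 (1993), 11--20.

\bibitem[CZ08]{CZ08} P. Corvaja and U. Zannier, \emph{Some cases of Vojta's conjecture on integral points over function fields}, J. Algebraic Geom. 17 (2008), 295--333.

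\bibitem[CZ13a]{CZ13} P. Corvaja and U. Zannier, \emph{Algebraic hyperbolicity of ramified covers of $\G_m^2$ (and integral points on affine subsets of $\PP^2$)}, J. Differential Geom. 93 (2013), 355--377.

\bibitem[CZ13b]{CZp} P. Corvaja and U. Zannier, \emph{Greatest common divisors of $u-1$, $v-1$ in positive characteristic and rational points on curves over finite fields}, J. Eur. Math. Soc. 15 (2013), 1927--1942.

\bibitem[Der]{Der} H. Derksen, \emph{A Skolem--Mahler--Lech theorem in positive characteristic and finite automata}, Invent. Math. 168 (2007), 175--224.

\bibitem[DM]{DM} H. Derksen and D. Masser, \emph{Linear equations over multiplicative groups, recurrences, and mixing I}, Proc. Lond. Math. Soc. 104 (2012), 1045--1083.

\bibitem[FMZ]{FMZ} C. Fuchs, V. Mantova and U. Zannier, \emph{On fewnomials, integral points, and a toric version of Bertini's theorem}, J. Amer. Math. Soc. 31 (2018), 107--134.

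\bibitem[GH+]{Gan} F. Gandini, M. Hering, D. Maclagan, F. Mohammadi, J. Rajchgot, A. K. Wheeler and J. Yu, \emph{Toric and tropical Bertini theorems in positive characteristic}, arXiv:2111.13214.

\bibitem[Gao]{Gao} G. Gao, \emph{GCD and ABC inequalities for abelian varieties over function fields}, arXiv:2610.20379.

\bibitem[GV]{GV} A. Garcia and J. F. Voloch, \emph{Wronskians and linear independence in fields of prime characteristic}, Manuscripta Math. 59 (1987), 457--469.

\bibitem[GNSW]{GNSW} J. Guo, K. D. Nguyen, C.-L. Sun and J. T.-Y. Wang, \emph{Vojta's abc conjecture for algebraic tori and applications over function fields}, arXiv:2106.15881.

\bibitem[GSW]{GSW} J. Guo, C.-L. Sun and J. T.-Y. Wang, \emph{On Pisot's $d$-th root conjecture for function fields and related GCD estimates}, arXiv:2010.01896.

\bibitem[HW]{HW} L.-C. Hsia and J. T.-Y. Wang, \emph{The ABC theorem for higher-dimensional function fields}, Trans. Amer. Math. Soc. 356 (2004), 2871--2887.

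\bibitem[Lev]{Lev} A. Levin, \emph{Greatest common divisors and Vojta's conjecture for blowups of algebraic tori}, Invent. Math. 215 (2019), 493--533.

\bibitem[LZZ]{LZZ} K. Liu, L. Zhang and S. Zhang, \emph{A curvature proof of Vojta's geometric height inequality}, arXiv:2612.33126.

\bibitem[MS]{MS} R. Moosa and T. Scanlon, \emph{$F$-structures and integral points on semiabelian varieties over finite fields}, Amer. J. Math. 126 (2004), 473--522.

\bibitem[Mum]{Mum} D. Mumford, \emph{Stability of projective varieties}, Enseign. Math. 23 (1977), 39--110.

\bibitem[OAI]{OAI} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}, preprint, December 2026.

\bibitem[Pen]{Peng} X. Peng, \emph{The truncated Vojta inequality over function fields}, preprint, hexagon:2612.02436 (2026).

\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

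\bibitem[Sil]{Sil} J. H. Silverman, \emph{Common divisors of $a^n-1$ and $b^n-1$ over function fields}, New York J. Math. 10 (2004), 37--43.

\bibitem[Ste]{Ste} N. Steinmetz, \emph{Eine Verallgemeinerung des zweiten Nevanlinnaschen Hauptsatzes}, J. Reine Angew. Math. 368 (1986), 134--141.

\bibitem[Sti]{Sti} H. Stichtenoth, \emph{Algebraic function fields and codes}, 2nd ed., Springer, 2009.

\bibitem[SV]{SV} K.-O. St\"ohr and J. F. Voloch, \emph{Weierstrass points and curves over finite fields}, Proc. London Math. Soc. 52 (1986), 1--19.

\bibitem[Szp]{Szp} L. Szpiro, \emph{Propri\'et\'es num\'eriques du faisceau dualisant relatif}, Ast\'erisque 86 (1981), 44--78.

\bibitem[Tur]{Tur} A. Turchet, \emph{Fibered threefolds and Lang--Vojta's conjecture over function fields}, Trans. Amer. Math. Soc. 369 (2017), 8537--8558.

\bibitem[Wan]{Wan} J. T.-Y. Wang, \emph{The truncated second main theorem of function fields}, J. Number Theory 58 (1996), 139--157.

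\bibitem[Zan00]{Zan00} U. Zannier, \emph{A proof of Pisot's $d$th root conjecture}, Ann. of Math. 151 (2000), 375--383.

\bibitem[Zan10]{Zan10} U. Zannier, \emph{Hilbert irreducibility above algebraic groups}, Duke Math. J. 153 (2010), 397--425.

\end{thebibliography}

\end{document}
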